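\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{D}[Th]{Definition}
\newtheorem{Proposition}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Co}{\mathbb C}
\newcommand{\Di}{\mathbb D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F_{\infty}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\title{K\"ahler Groups Quasi-Isometric to Solvable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that a K\"ahler group which is quasi-isometric to a solvable group, or to
any elementary amenable group, is virtually nilpotent. The same holds for
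every quotient of a K\"ahler group whose kernel does not map onto a free group of
infinite rank.
\end{abstract}

\section{Introduction.}
We begin with two standard notions.
\begin{D}
Finitely generated groups $H$ and $\Lambda$, equipped with word metrics, are
quasi-isometric if for some $L\geq 1$ there is a map $q:H\to\Lambda$ with
$L$-dense image such that
$$
L^{-1}d(h,h')-L\leq d(q(h),q(h'))\leq L\,d(h,h')+L\qquad (h,h'\in H).
$$
The elementary amenable groups form the smallest class which contains the finite
and the abelian groups and is closed under subgroups, quotients, extensions and
directed unions.
\end{D}
A {\em K\"ahler group} is the fundamental group of a compact K\"ahler manifold.
We write $\cF$ for the free group of countably infinite rank. The main theorem
restricts all groups in the quasi-isometry class of an amenable quotient of a
K\"ahler group.
\begin{Th}\label{te1}
Let $M$ be a compact K\"ahler manifold and let
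$$
\{1\}\longrightarrow F\longrightarrow\pi_{1}(M)\longrightarrow H\longrightarrow\{1\}
$$
be exact, where $H$ is amenable and $\cF$ is not a quotient of $F$. Let $\Lambda$
be any finitely generated group quasi-isometric to $H$. Then
\begin{description}
\item[{\rm (a)}] for every non-zero homomorphism $\chi:\Lambda\to\R$ the set
$\{\chi\geq 0\}$ spans a connected subgraph of the Cayley graph of $\Lambda$;
equivalently {\rm [BNS]}, the group $[\Lambda,\Lambda]$ is finitely generated;
\item[{\rm (b)}] if $\Lambda$ acts on $\Co$ by affine maps
$z\mapsto a(\lambda)z+b(\lambda)$ without a common fixed point, then
$|a(\lambda)|=1$ for all $\lambda$.
\end{description}
\end{Th}
From this we deduce
\begin{Th}\label{te2}
Let $G$ be a K\"ahler group and $F$ a normal subgroup such that $\cF$ is not a
quotient of $F$. If $G/F$ is quasi-isometric to a finitely generated elementary
amenable group, then $G/F$ is virtually nilpotent. In particular, a K\"ahler
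group quasi-isometric to a solvable group is virtually nilpotent.
\end{Th}
\begin{Cor}\label{co1}
{\rm (a)} An amenable K\"ahler group which is quasi-isometric to a finitely
generated linear group, over any field, is virtually nilpotent.

{\rm (b)} No K\"ahler group is quasi-isometric to an amenable, properly ascending
HNN extension of a finitely generated group.
\end{Cor}
Part (b) applies to the finitely presented amenable groups of Grigorchuk [Gri] and
of Bartholdi and Vir\'ag [BV], which are not elementary amenable.
\begin{Rem}
{\rm (1) Following work of Arapura and Nori [AN] and Campana [Ca], Brudnyi [Br]
introduced the above condition on $F$. He showed that if $G/F$ is solvable of
finite rank, then it is virtually nilpotent modulo a torsion subgroup. Delzant
[De] then computed the Bieri--Neumann--Strebel invariant of a K\"ahler group and
proved that every solvable K\"ahler group is virtually nilpotent. Napier and
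Ramachandran [NR] proved that a properly ascending HNN extension is not itself a
K\"ahler group.\\
(2) Virtual solvability is not preserved by quasi-isometries [Dy], so Theorem
\ref{te2} does not reduce to these results. It does so for special classes known
to be quasi-isometrically rigid; for polycyclic groups such rigidity is the
subject of the recent preprint [O1]. The only rigidity result we use is Gromov's
theorem on polynomial growth [Gr1].\\
(3) The proofs cited in (1) start from a character of the K\"ahler group, and a
quasi-isometry does not provide one. We work instead with a random
quasi-isometry, as in Shalom [Sh], and construct positive harmonic functions of
the kind known to exist on affine groups (see [MY]). Lemma \ref{wedge} is a
quantitative form of the cup product lemma of [Gr2], [DG], [NR]. The main new
point is Lemma \ref{lower}. It bounds our functions from below by an arbitrarily
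small negative power of a parameter $R$, whereas the errors decay like a fixed
power of $R$.\\
(4) Some condition on $F$ is needed, as every finitely generated group is a
quotient of a surface group. We do not decide whether every amenable K\"ahler
group is virtually nilpotent. For instance, we obtain no conclusion about the
finitely presented simple amenable group of [O2].}
\end{Rem}

\section{Proof of Theorem \ref{te1}.}
The two parts of the theorem are treated together by means of the following
notion. The model is a tree with a fixed end, where $A_w$ is the ray from $w$ to
that end.
\begin{D}
A branching action of $\Lambda$ consists of a measure preserving Borel action on a
standard $\sigma$-finite measure space $(W,m)$, a non-zero homomorphism
$\chi:\Lambda\to\R$, a Borel function $t:W\to\R$ with
$t(\lambda w)=t(w)+\chi(\lambda)$, a point $o$ with $t(o)=0$, and sets
$A_w\subset\{t>t(w)\}$, $w\in W$. The relation $x\in A_w$ is required to be Borel
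and $\Lambda$-invariant and, with $A:=A_o$, to satisfy:
\begin{description}
\item[{\rm (B1)}] $t$ sends $m|_{A_w}$ to the Lebesgue measure on $(t(w),\infty)$;
\item[{\rm (B2)}] $\int_{A\triangle\lambda A}(1+|t|)\,dm<\infty$ for all
$\lambda\in\Lambda$;
\item[{\rm (B3)}] for every $T$ there are a Borel set $V\supset A\cap\{t\leq T\}$
and $g_0,g_1\in\Lambda$ such that $g_0V$, $g_1V$ are disjoint subsets of $V$ and
$\sup_{w\in V}m(A\setminus A_w)<\infty$.
\end{description}
\end{D}
\begin{Lm}\label{branch}
A finitely generated group $\Lambda$ for which {\rm (a)} or {\rm (b)} of Theorem
\ref{te1} fails has a branching action.
\end{Lm}
\pf Suppose that (a) fails. Changing the sign of $\chi$, we find two distinct
components $U^0,U^1$ of the subgraph $\{\chi\leq 0\}$. We use the usual tree of
components (cf. [Le]). Let $W$ be the set of pairs $(t,U)$, where $U$ is a
component of $\{\chi\leq t\}$. Let $m$ be the Lebesgue measure in $t$ times the
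counting measure in $U$. Put $A_{(t,U)}=\{(t',U'):t'>t,\ U'\supset U\}$ and
$o=(0,U_0)$, where $U_t$ denotes the component of $1$ in $\{\chi\leq t\}$.
Condition (B1) is clear. Condition (B2) holds since $A$ and $\lambda A$ agree for
large $t$.

For (B3) choose $\lambda_i\in U^i$, increase $T\geq 0$ so that
$\lambda_0,\lambda_1\in U_T$, and put $V=\{(t,U):t\leq T,\ U\subset U_T\}$. Let
$g_i=\lambda_i s^N$, where $s$ is a generator with $\chi(s)<0$. Then $g_i\in U^i$,
and $g_iU_T$ is the component of $g_i$ in $\{\chi\leq T+\chi(g_i)\}$. For large $N$
it lies in $U^i$. This gives (B3).

Suppose that (b) fails. Put $W=\Co\times\R$, $\chi=\log|a|$, $o=(0,0)$,
$$
\lambda(z,t)=(a(\lambda)z+b(\lambda),\,t+\chi(\lambda)),\qquad
dm=\pi^{-1}e^{-2t}\,d{\rm Area}(z)\,dt ,
$$
and $A_{(z,t)}=\{(z',t'):t'>t,\ |z'-z|<e^{t'}\}$. Then (B1) holds. Two discs of
radius $e^{t'}$ centred at $0$ and $z$ differ by an area $O(|z|e^{t'})$. This gives
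(B2), and also the last condition in (B3) for $V=\{|z|\leq e^T,\ t\leq T\}$. The
group contains a contraction and, having no common fixed point, a conjugate of it
with a different fixed point. Increase $T$ so that both fixed points lie in
$\{|z|<e^T\}$, and take for $g_0,g_1$ high powers of these contractions.\eop

Most of the work goes into the next statement.
\begin{Proposition}\label{pro1}
Let $Y\to M$ be a regular covering of a compact K\"ahler manifold of dimension
$n\geq 2$ with amenable deck group $H$. Suppose that $H$ is quasi-isometric to a
group $\Lambda$ with a branching action. Then there is a random family
$(p_h)_{h\in H}$ of positive pluriharmonic functions on $Y$ such that
\begin{description}
\item[{\rm (i)}] the forms $d\log p_h$ are uniformly bounded, and
$\partial p_h\wedge\partial p_{h'}=0$ for all $h,h'$;
\item[{\rm (ii)}] the law of the family is invariant under
$(p_h)\mapsto(p_{g^{-1}h}\circ g^{-1})$, $g\in H$;
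\item[{\rm (iii)}] $p_1$ is non-constant with positive probability.
\end{description}
\end{Proposition}
\pf Let $\omega$ be the K\"ahler form, scaled so that $M$ has volume $1$. Fix a
relatively compact fundamental domain $B\subset Y$ and a point $y_0\in B$. We put
$\Delta=d^*d$ and $d^c=i(\bar\partial-\partial)$. Thus
${\rm tr}\,dd^c\varphi=-\Delta\varphi$, and $d\varphi\wedge d^c\varphi$ is a
non-negative form with trace $|d\varphi|^2$.

Let $\cQ$ be the space of all maps $H\to\Lambda$ as in Definition 1.1, for a fixed
$L$ such that $\cQ\neq\emptyset$, with the topology of pointwise convergence. It
carries commuting actions $(hq)(x)=q(h^{-1}x)$ and $(\lambda q)(x)=\lambda q(x)$.
The compact open set $\Omega=\{q:q(1)=1\}$ is a fundamental domain for $\Lambda$.
Since $H$ is amenable, $\Omega=\cQ/\Lambda$ has an ergodic $H$-invariant probability
measure. We extend it to an $H\times\Lambda$-invariant measure $\mu$ on $\cQ$.

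The group $H\times\Lambda$ acts on $Y\times\cQ\times W$ by
$(y,q,w)\mapsto(hy,\lambda hq,\lambda w)$. {\em All functions and forms on this
space will be invariant, and all derivatives are taken along the leaves
$Y\times\{(q,w)\}$.} Put
$$
\la\varphi\ra=\int_{B\times\Omega\times W}\varphi\;dy\,d\mu\,dm,\qquad
\|\varphi\|=\la|\varphi|^2\ra^{1/2}.
$$
For objects independent of $w$ we write $\la\cdot\ra_0$, $\|\cdot\|_0$ for the
integrals over $B\times\Omega$. A compact set ${\mathcal C}\subset Y\times\cQ$ is
covered by finitely many translates of $B\times\Omega$. So the integral of
$\varphi\geq 0$ over ${\mathcal C}\times W$ is at most a constant times
$\la\varphi\ra$.

Integration over $\Omega\times W$ turns an invariant form into a form on $M$.
Hence Stokes' formula holds for $\la\cdot\ra$. Square integrable functions are the
sections of a flat bundle over $M$ with fibre $L^2(\Omega\times W)$. If $\varphi$
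and its first two derivatives are square integrable, Stokes' formula gives
\begin{equation}\label{boch}
\la dd^c\varphi\wedge dd^c\varphi\wedge\omega^{n-2}\ra=0,
\qquad\mbox{that is,}\qquad \|dd^c\varphi\|=\|\Delta\varphi\| .
\end{equation}

The first lemma transfers estimates from $Y$ to $\Lambda$. We put
$\tilde\varphi(w)=\int_{B\times\Omega}\varphi(y,q,w)\,dy\,d\mu$.
\begin{Lm}\label{transfer}
There is a compactly supported probability measure $\rho$ on $Y\times\cQ$ such that
the average $\bar\varphi(w)=\int\varphi(y,q,w)\,d\rho$ has the following properties.
If $\varphi\geq 0$, then
\begin{equation}\label{comp}
C^{-1}\tilde\varphi(w)\leq\bar\varphi(w)\leq C\sum_{|\lambda|\leq L}\tilde\varphi(\lambda w).
\end{equation}
For each $\lambda$ there is a compact set ${\mathcal C}_\lambda\subset Y\times\cQ$
such that, for $\varphi$ locally Lipschitz in $y$,
\begin{equation}\label{poin}
|\bar\varphi(\lambda w)-\bar\varphi(w)|\leq
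C_\lambda\int_{{\mathcal C}_\lambda}|d\varphi(y,q,w)|\,dy\,d\mu .
\end{equation}
If moreover $\|\varphi\|<\infty$ and $V$ is as in {\rm (B3)}, then
\begin{equation}\label{hardy}
\int_V\bar\varphi^2\,dm\leq C_V\|d\varphi\|^2 .
\end{equation}
\end{Lm}
\pf Let $N(q,\lambda,\cdot)$ be the uniform probability distribution on
$\{h:d(q(h),\lambda)\leq L\}$. This set is non-empty and of bounded size. Let
$\rho$ be the normalization of $dy|_B\times N(q,1,1)\,d\mu(q)$. Then (\ref{comp}) is
immediate.

By the $\Lambda$-invariance of $\mu$, the value $\bar\varphi(\lambda w)$ is obtained
from $\bar\varphi(w)$ on replacing $N(q,1,1)$ by $N(q,\lambda^{-1},1)$. Insert
$1=\sum_hN(q,1,h)$ and substitute $hq$ for $q$ in the term with index $h$. This
yields
$$
\bar\varphi(\lambda w)=\int\sum_hN(q,\lambda^{-1},h)\,\varphi(hy,q,w)\,d\rho .
$$
Only $h$ in a finite set depending on $\lambda$ occur here. So (\ref{poin}) follows
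from the Poincar\'e inequality on a large domain in $Y$.

For (\ref{hardy}) put
$e^2=\sum_{i}\|\bar\varphi\circ g_i-\bar\varphi\|_{L^2(W)}^2$. By (\ref{poin}),
$e\leq C\|d\varphi\|$. As $g_0V$ and $g_1V$ are disjoint subsets of $V$, we have
$\sum_i\|\bar\varphi\circ g_i\|^2_{L^2(V)}\leq\|\bar\varphi\|^2_{L^2(V)}<\infty$.
The triangle inequality now gives
$\sqrt2\,\|\bar\varphi\|_{L^2(V)}\leq\|\bar\varphi\|_{L^2(V)}+e$.\eop

Choose $\varpi\in C_0^\infty(Y)$ with $\varpi\geq 0$ and
$\sum_h\varpi(h^{-1}y)=1$. A function $k$ on $W$ determines the invariant function
$$
k^\sharp(y,q,w)=\sum_h\varpi(h^{-1}y)\,k(q(h)^{-1}w).
$$
Put $\tau=t^\sharp$ and $a=(1_A)^\sharp$. Let $S\subset\Lambda$ be a finite set
containing the ball of radius $L$ and all $q(h)$ which occur in this sum over
$\bar B\times\Omega$. Put $E=\bigcup_{\lambda\in S}A\triangle\lambda A$. Over
$B\times\Omega$ the function $\tau-t(w)$ is bounded and independent of $w$, and
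\begin{equation}\label{leak}
a=1_A(w),\quad da=0\quad\mbox{for }w\notin E;\qquad\int_E(1+|t|)\,dm<\infty .
\end{equation}
The form $d\tau$ is bounded and independent of $w$.

Let $\mathcal D$ be the space of invariant functions on $Y\times\cQ$ which are
smooth in $y$ and bounded together with all derivatives. Let $\theta$ be the
projection of $d\tau$ to the orthogonal complement of $d\mathcal D$ for
$\|\cdot\|_0$. Applying (\ref{poin}) to $\tau+g$, $g\in\mathcal D$, we get
$|\chi(\lambda)|\leq C'_\lambda\|d\tau+dg\|_0$. Hence $\theta\neq 0$. Multiplying
$t$, $\chi$ and $m$ by the same constant, we may assume that $\|\theta\|_0=1$.

Now let $R$ be a large parameter. {\em Constants will never depend on $R$.} Put
$$
\varepsilon=R^{-3},\qquad
\beta=R^{-2}\,\bigl(1_{A\cap\{R\leq t\leq R\log R\}}\bigr)^\sharp .
$$
On each leaf the equation
$$
\Delta f+\varepsilon f=\beta(1-f)
$$
has a unique bounded solution, because $Y$ has bounded geometry. It is smooth and
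$0\leq f\leq 1$. By uniqueness $f$ is invariant. Set $u=Rf$ and
$\sigma=R\beta(1-f)$, so that $u=(\Delta+\varepsilon)^{-1}\sigma$ and
$0\leq\sigma\leq R\beta\leq 1/R$.
\begin{Lm}\label{basic}
We have $|du|+|\nabla du|\leq Cu$, and
$$
\la\sigma\ra\leq C,\qquad\la|\Delta u|\ra\leq C,\qquad
\|dd^cu\|^2\leq C/R,\qquad\|d\log(1+u)\|\leq C .
$$
\end{Lm}
\pf On a leaf, $R^2\beta$ is a sum of translates of $\varpi$, and
$f\geq(\Delta+2)^{-1}\beta$ by the maximum principle. So $f(y)\geq cR^{-2}$ whenever
$\beta\not\equiv 0$ on the unit ball around $y$. In all cases the $C^1$ norm of
$\beta$ on this ball is therefore at most $Cf(y)$. The Harnack and Schauder
estimates now give the first assertion.

Consider the functional
$$
{\mathcal E}(\varphi)=\la|d\varphi|^2+\varepsilon\varphi^2+\beta(1-\varphi)^2\ra .
$$
Its minimizer takes values in $[0,1]$ and solves our equation on almost every leaf,
so it equals $f$. Testing the equation against $f$ gives
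${\mathcal E}(f)=\la\beta(1-f)\ra$. Compare $f$ with $a\,\eta(\tau)$, where $\eta$
equals $1$ on $[R/2,2R\log R]$, vanishes outside $[R/4,3R\log R]$ and is linear in
between. By (B1) and (\ref{leak}),
$$
{\mathcal E}(a\,\eta(\tau))\leq
C\bigl(R^{-1}+m(E\cap\{t>R/5\})+\varepsilon R\log R+R^{-2}\bigr)\leq C/R .
$$
Hence $\la\sigma\ra\leq C$.

The kernel of $(\Delta+\varepsilon)^{-1}$ is positive, symmetric and of mass
$1/\varepsilon$, so $\varepsilon\la u\ra=\la\sigma\ra$. This bounds
$\la|\Delta u|\ra$. By (\ref{boch}),
$\|dd^cu\|^2=\|\Delta u\|^2\leq\|\sigma\|^2\leq C/R$. Finally, integrating
$\Delta\log(1+u)=(1+u)^{-1}\Delta u+|d\log(1+u)|^2$ gives the last estimate.\eop

Thus $u$ is pluriharmonic up to an error $R^{-1/2}$. This is useful only where $u$
is much larger than the error. Put $v=\max\{0,-\log(u+1/R)\}$, so that
$0\leq v\leq\log R$.
\begin{Lm}\label{lower}
For every $\delta_0>0$ there is a set $K=A\cap\{T_1\leq t\leq T_2\}$, $0<T_1<T_2$,
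such that for all large $R$
$$
\frac1{m(K)}\int_K\bar v\,dm\leq\delta_0\log R .
$$
\end{Lm}
\pf We combine Moser's logarithmic estimate with an approximate corrector in the
sense of homogenization theory. Fix $0<\delta<1$. Choose $g\in\mathcal D$ so that
$s=\tau+g$ satisfies $\|ds\|_0\leq 1+\delta$. The pointwise scalar product
$J=(ds,\theta)$ is square integrable and $\la J\ra_0=\|\theta\|_0^2=1$. Since $\mu$
is ergodic, the square integrable harmonic functions on $Y\times\cQ$ are constant.
So $\Delta\mathcal D$ is dense among the functions of mean zero, and we can write
$$
J=1+\Delta b+e,\qquad b\in{\mathcal D},\quad\|e\|_0\leq\delta .
$$
We fix $T$ large in terms of $\delta,g,b$ and then let $R\to\infty$. The symbols
$O$ and $o$ may depend on these choices. By (B1) and (\ref{leak}), if $k$ is bounded
with compact support in $[T/2,\infty)$ and $\varphi$ is independent of $w$, then
\begin{equation}\label{vol}
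\Bigl|\la a^2k(s)\varphi\ra-\la\varphi\ra_0\int_{\R}k\Bigr|\leq
m(E)\sup|k|\;\la|\varphi|\ra_0 .
\end{equation}
Put $\ell=\log(f+R^{-2})$. Then
$$
|\ell|\leq 2\log R,\qquad|d\ell|\leq C,\qquad\Delta\ell\geq|d\ell|^2-\varepsilon .
$$

{\em Step 1.} Let $z(x)=\sqrt x$ on $[T,R\log R]$. Let $z$ vanish outside
$[T/2,2R\log R]$ and be linear in between. Then
$\int z'^2=(1/4+o(1))\log R$. Put $\zeta=a\,z(s)$. We have
$\|z(s)\,da\|=O(1)$ by (\ref{leak}), so (\ref{vol}) gives
$2\|d\zeta\|\leq(1+\delta+o(1))\sqrt{\log R}$. Multiplying the inequality for
$\Delta\ell$ by $\zeta^2$ and integrating, we get
$\|\zeta d\ell\|^2\leq 2\|\zeta d\ell\|\,\|d\zeta\|+\varepsilon\|\zeta\|^2$. The last
term is $o(1)$. Hence
\begin{equation}\label{moser}
\|\zeta\,d\ell\|\leq(1+\delta+o(1))\sqrt{\log R}.
\end{equation}

{\em Step 2.} Fix a smooth $\eta_0\geq 0$ supported in $[1,2]$, with integral $1$
and $\eta_0\geq 1$ on $[5/4,7/4]$. Let $\eta$ vanish outside $[T,\frac12R\log R]$,
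have derivative $T^{-1}\eta_0(x/T)$ for $x\leq 2R$, and decrease linearly from $1$
to $0$ on $[2R,\frac12R\log R]$. The integral of $a^2\eta(s)\ell$ over $W$ is a
bounded Lipschitz function on $Y\times\cQ$, so its differential is orthogonal to
$\theta$. That is,
\begin{equation}\label{flux}
\la a^2\eta'(s)J\ell\ra+\la a^2\eta(s)(d\ell,\theta)\ra+
\la\eta(s)\,\ell\,(d(a^2),\theta)\ra=0 .
\end{equation}
By (\ref{vol}), $\|a\,\eta(s)s^{-1/2}\theta\|^2\leq(1+o(1))\log R$. Together with
(\ref{moser}), this bounds the second term of (\ref{flux}) by
$(1+\delta+o(1))\log R$. The third term is at most
$C\,m(E\cap\{t>T/2\})\log R\leq\delta\log R$.

Next consider the part of the first term where $2R\leq s\leq\frac12R\log R$. Here
$|\eta'|\leq C/(R\log R)$, and the points with $w\in E$ contribute $o(1)$. The
remaining points with $a\neq 0$ form a region on which $\beta=R^{-2}$, and on which
the integrals of $|J|$ and $J^2$ are $O(R\log R)$. Since $\la\sigma\ra\leq C$, the
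subset of this region where $f<1/2$ has measure $O(R)$. By the Cauchy--Schwarz
inequality this subset contributes $O(\sqrt{\log R})$. On the rest of the region
$|\ell|\leq 1$, and the contribution is $O(1)$.

Therefore, with $\xi=a^2\,T^{-1}\eta_0(s/T)$,
$$
\la\xi J\ell\ra\geq-(1+2\delta+o(1))\log R .
$$

{\em Step 3.} For large $T$, (\ref{vol}) gives $|\la\xi\ra-1|\leq\delta$ and
$|\la\xi e\ell\ra|\leq 4\delta\log R$. Also $\la|d\xi|\ra\leq C_g/T$, whence
$$
|\la\xi\ell\,\Delta b\ra|=|\la(d(\xi\ell),db)\ra|\leq\delta\log R+O(1).
$$
So $\la\xi\ell\ra\geq-(1+8\delta)\log R$. As $\log(u+1/R)=\ell+\log R$, the main
terms cancel and
$$
\la\xi\log(u+1/R)\ra\geq-9\delta\log R .
$$
We have $v\leq\log(1+u)-\log(u+1/R)$. The points with $w\in E$ contribute at most
$CT^{-1}m(E)\log R\leq\delta\log R$ to $\la\xi\log(1+u)\ra$. At the other points of
the support of $\xi$ we have $w\in A\cap\{t\leq 3T\}$. They contribute $O(1)$ by
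(\ref{comp}), (\ref{hardy}) and Lemma \ref{basic}. Thus
$\la\xi v\ra\leq 11\delta\log R$.

Take $K=A\cap\{4T/3\leq t\leq 5T/3\}$, so that $m(K)=T/3$. If $|\lambda|\leq L$ and
$w\in\lambda K\setminus E$, then $\xi\geq 1/T$ on $B\times\Omega\times\{w\}$. By
(\ref{comp}),
$$
\int_K\bar v\,dm\leq C\bigl(T\la\xi v\ra+m(E)\log R\bigr)\leq C'\delta\,m(K)\log R
$$
provided that $T\geq m(E)/\delta$. The constant $C'$ does not depend on $\delta$, and
the lemma follows.\eop

We can now locate points at which $u$ is neither too small nor nearly constant. Put
$\kappa=1/20$.
\begin{Lm}\label{grad}
There are constants $C_0,c>0$, a compact set $B'\subset Y$ and, for each large $R$, a
probability measure $\nu\leq C_0m$ on $W$ with the following properties. For
$\nu$-almost all $w$,
$$
t(w)\geq-C_0\log R,\qquad m(A\setminus A_w)\leq C_0 .
$$
If $\mathcal G$ is the set of $(q,w)\in\Omega\times W$ with
$C_0^{-1}R^{-\kappa}\leq u(y_0,q,w)\leq C_0$, then
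$$
\int_{\mathcal G}\int_{B'}|d\log u|\;dy\,d\mu\,d\nu\geq c .
$$
\end{Lm}
\pf Take $K$ from Lemma \ref{lower} with $\delta_0=\kappa/4$, and take
$V\supset K$, $g_0$, $g_1$ from (B3). Choose $w_0$ uniformly in $K$. Let $w_{j+1}$ be
$g_0w_j$ or $g_1w_j$ according to independent tosses of a fair coin. The images of
$K$ under the $2^j$ positive words of length $j$ in $g_0,g_1$ are disjoint subsets of
$V$. So the law $\nu_j$ of $w_j$ is carried by $V$ and has density at most
$2^{-j}/m(K)$.

Put $\varphi=\min\{v,\kappa\log R\}$ and $r=\lceil\log_2R\rceil$. Then
$\int\bar\varphi\,d\nu_0\leq\frac14\kappa\log R$. On the other hand, (\ref{hardy}) and
Lemma \ref{basic} give
$$
\int\log(1+u)\,d\rho\,d\nu_r\leq C\,2^{-r/2}\leq CR^{-1/2}.
$$
Hence $u\leq R^{-1/4}$ with $\rho\times\nu_r$-probability $1-o(1)$, and so
$\int\bar\varphi\,d\nu_r\geq\frac34\kappa\log R$.

Sum (\ref{poin}) along $w_0,\dots,w_r$ and divide by $r$. With
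$\nu'=r^{-1}\sum_{j<r}\nu_j$ and
${\mathcal C}={\mathcal C}_{g_0}\cup{\mathcal C}_{g_1}$ we obtain
$$
\int_W\int_{\mathcal C}|d\varphi|\;dy\,d\mu\,d\nu'\geq c'>0 .
$$
The set $\mathcal C$ is covered by finitely many sets $B'\times\lambda\Omega$ with
$B'$ compact. For one of these $\lambda$ the measure $\nu=\lambda^{-1}\nu'$ satisfies
$\int_W\int_{B'\times\Omega}|d\varphi|\,dy\,d\mu\,d\nu\geq c$.

Now $|d\varphi|\leq|d\log u|$, and $d\varphi=0$ unless
$R^{-\kappa}\leq u+1/R\leq 1$. Since $|du|\leq Cu$, only $(q,w)\in\mathcal G$
contribute if $C_0$ is large. The other properties of $\nu$ follow from (B2), (B3)
and $r=O(\log R)$.\eop

It remains to compare the functions $u_w=u(\cdot,q,w)$ for different $w$. Let
$D\geq 1$. For $x\in W$ put $W_x=\{w:x\in A_w,\ t(x)-t(w)\leq D\}$ and
$$
(I\varphi)(y,q,x)=\int_{W_x}\varphi(y,q,w)\,dm(w).
$$
The operator $I$ preserves invariance, and $\la I\varphi\ra=D\la\varphi\ra$ by (B1)
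and Fubini's theorem. Set $\psi=I(1-e^{-u})$ and $\Psi=\log(1+\psi)$.
\begin{Lm}\label{wedge}
With constants independent of $D$ we have $|d\Psi|\leq C$, $\|\Psi\|<\infty$,
$\|d\Psi\|^2\leq CD$, and
$$
\Bigl\la e^{-2\Psi}\int_{W_x\times W_x}e^{-u_w-u_{w'}}\,
|\partial u_w\wedge\partial u_{w'}|^2\,dm(w)\,dm(w')\Bigr\ra\leq CD^2R^{-1/2}.
$$
\end{Lm}
\pf The function $\psi\leq Iu$ is integrable. By Lemma \ref{basic} and the
inequality $e^{-u}(u+u^2)\leq C(1-e^{-u})$, we may differentiate twice under the
integral sign, and $|d\psi|+|\nabla d\psi|\leq C\psi$. So the first two derivatives
of $\Psi$ are bounded by $C\min\{\psi,1\}$. They are thus integrable and square
integrable. Also $\Psi^2\leq\psi$.

We have $dd^c\Psi=Z-P$, where
$$
P=\frac{I(e^{-u}du\wedge d^cu)}{1+\psi}+d\Psi\wedge d^c\Psi,\qquad
Z=\frac{I(e^{-u}dd^cu)}{1+\psi}.
$$
Here $P\geq 0$ and $|P|\leq C$. Since $\la\Delta\Psi\ra=0$,
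$$
\la{\rm tr}\,P\ra=\la{\rm tr}\,Z\ra\leq\la I|\Delta u|\ra\leq CD .
$$
Hence $\|d\Psi\|^2\leq CD$ and $\|P\|^2\leq CD$.

To estimate $Z$, write $e^{-u}=1-(1-e^{-u})$. The Cauchy--Schwarz inequality gives
$$
|Z|\leq|dd^cIu|+\bigl(I|dd^cu|^2\bigr)^{1/2}.
$$
The second term has norm at most $C(D/R)^{1/2}$ by Lemma \ref{basic}. For the first,
note that $Iu=(\Delta+\varepsilon)^{-1}I\sigma$, so $\|dd^cIu\|\leq\|I\sigma\|$ by
(\ref{boch}). Over $B\times\Omega$ we have
$$
I\sigma\leq R\,I\beta\leq R^{-1}\sum_{\lambda\in S}
m\bigl(\lambda A\cap\{t(x)-D\leq t\leq t(x)\}\bigr)\leq CD/R ,
$$
and $\la I\sigma\ra\leq CD$. Consequently $\|Z\|\leq CDR^{-1/2}$.

By (\ref{boch}), $\la(Z-P)^2\wedge\omega^{n-2}\ra=0$. Therefore
$$
\la P^2\wedge\omega^{n-2}\ra\leq C(\|P\|\,\|Z\|+\|Z\|^2)\leq CD^2R^{-1/2}.
$$
When $P^2\wedge\omega^{n-2}$ is expanded, all terms are non-negative. Moreover,
$du_w\wedge d^cu_w\wedge du_{w'}\wedge d^cu_{w'}\wedge\omega^{n-2}$ is a positive
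constant times $|\partial u_w\wedge\partial u_{w'}|^2\omega^n$. This proves the
lemma.\eop

We now construct the family $(p_h)$. Choose $q\in\Omega$ with law $\mu$. Given $q$,
choose independent points $w_h\in W$, $h\in H$, with laws $q(h)\nu$. Put
$$
p_h=\frac{u(\cdot,q,w_h)}{u(hy_0,q,w_h)}\qquad\mbox{if}\quad
C_0^{-1}R^{-\kappa}\leq u(hy_0,q,w_h)\leq C_0 ,
$$
and $p_h=1$ otherwise. This recipe makes sense for all $q\in\cQ$. The resulting law
depends only on the $\Lambda$-orbit of $q$, and does so $H$-equivariantly. So (ii)
holds.

We have $p_h(hy_0)=1$ and $|dp_h|+|\nabla dp_h|\leq Cp_h$. Hence, for all $R$, the
families lie in one compact metrizable space, whose topology is that of local $C^1$
convergence of each member. Pass to a weak limit of their laws along a sequence
$R\to\infty$. The limit satisfies (ii) and the bound in (i). It satisfies (iii) by
Lemma \ref{grad}.

Let $B''\subset Y$ be compact, and let ${\bf E}$ denote expectation. Before the limit
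is taken, Lemma \ref{basic} and $\nu\leq C_0m$ give
$$
{\bf E}\int_{B''}|dd^cp_1|^2\leq CR^{2\kappa-1}\longrightarrow 0 .
$$
So in the limit $p_1$ is almost surely pluriharmonic, and by (ii) so is every $p_h$.

Finally, fix $h\neq 1$. The element $q(h)$ takes finitely many values on $\Omega$. By
(B2) and Lemma \ref{grad}, $m(A\setminus A_{w_1})$ and $m(A\setminus A_{w_h})$ are
bounded. So there is a set $K'=A\cap\{t\leq T'\}$, independent of $R$, such that
almost surely
$$
m(K'\cap A_{w_1}\cap A_{w_h})\geq 2 .
$$
Take $D=2C_0\log R$. For large $R$ we then have $w_1,w_h\in W_x$ for every $x$ in this
intersection. By (\ref{comp}), (\ref{hardy}) and Lemma \ref{wedge},
$$
\int_\Omega\int_{K'}\Psi(y_0,q,x)\,dm(x)\,d\mu(q)\leq C\sqrt{\log R}.
$$
Therefore, for all $q$ outside a set of measure $o(1)$, the points $x\in K'$ with
$\Psi(y_0,q,x)>\kappa\log R$ have measure at most $1$. For such $q$ there is a set of
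points $x$ of measure at least $1$ for which $w_1,w_h\in W_x$ and
$e^{\Psi}\leq CR^\kappa$ on $B''$.

If neither $p_1$ nor $p_h$ was set equal to $1$, then $u_{w_1}$ and $u_{w_h}$ are
bounded on $B''$, and both normalizing factors are at least $C_0^{-1}R^{-\kappa}$.
Given $q$, the law of $(w_1,w_h)$ is at most $C_0^2\,m\times m$. Lemma \ref{wedge} now
yields
$$
{\bf E}\int_{B''}|\partial p_1\wedge\partial p_h|^2\leq
o(1)+C\,R^{6\kappa-1/2}\log^2R\longrightarrow 0 .
$$
Together with (ii), this shows that the limit satisfies (i). The proposition is
proved.\eop

The hypothesis on $F$ enters only through the next lemma.
\begin{Lm}\label{primitive}
Let $\widetilde M$ be the universal covering of $M$ and $Y=\widetilde M/F$, where
$\cF$ is not a quotient of $F$. Let $(p_j)$ be a family of positive pluriharmonic
functions on $Y$ with $\partial p_i\wedge\partial p_j=0$ for all $i,j$. Then there is
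a bounded smooth $1$-form $\gamma$ on $Y$ such that $d\gamma$ is a real $(1,1)$-form
and
$$
d\gamma\geq d\log p_j\wedge d^c\log p_j\qquad\mbox{for all }j .
$$
\end{Lm}
\pf We may assume that some $\vartheta=\partial p_{j_0}$ is non-zero at a point
$x_0\in\widetilde M$. Let $\mathcal K$ be the set of holomorphic maps $k$ from
$\widetilde M$ to the unit disc $\Di$ with $dk\wedge\vartheta=0$. On $\widetilde M$
each $p_j$ is the real part of a holomorphic map to a half-plane, and so gives an
element of $\mathcal K$. By Montel's theorem there is $k\in\mathcal K$ with
$k(x_0)=0$ for which $|dk(x_0)|$ is maximal. This maximum is positive.

{\em Every $k'\in\mathcal K$ is the composite of $k$ with a holomorphic self-map of
$\Di$.} To see this, note that $dk\wedge dk'=0$. Through a given point choose a small
disc on which $k$ is not constant. Its image under $(k,k')$ is an irreducible curve
germ $\{g=0\}\subset\Di^2$. Near a general point of the disc, $k'$ is a function of
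$k$. Hence $g(k,k')$ vanishes on an open set, and so near the given point. Thus
$(k,k')$ lifts locally to the normalization of a unique irreducible curve germ.

The irreducible curve germs in $\Di^2$ form a (disconnected) Riemann surface, and the
local lifts define a holomorphic map from $\widetilde M$ to one of its components.
This component carries a non-constant bounded holomorphic function, so its universal
covering is $\Di$. We obtain $k=\alpha\circ k''$ and $k'=\alpha'\circ k''$, where
$k''\in\mathcal K$, $k''(x_0)=0$, and $\alpha,\alpha'$ are self-maps of $\Di$. By the
Schwarz lemma and the choice of $k$, the map $\alpha$ is a rotation. This proves the
claim.

The group $F$ preserves $\mathcal K$, and $k$ has open image. By the claim, $k$ is
equivariant for a homomorphism $F\to{\rm Aut}(\Di)$. Call its image $\Phi$. Also
$p_j=\hat p_j\circ k$, where the $\hat p_j$ are $\Phi$-invariant positive harmonic
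functions on $\Di$, and $\hat p_{j_0}$ is not constant.

We use two consequences of the Schwarz lemma, for the metric of curvature $-1$.
First, a positive harmonic function $\hat p$ on a hyperbolic Riemann surface
satisfies $|d\log\hat p|\leq 1$. Second, a holomorphic map from $\widetilde M$ to such
a surface is Lipschitz. It therefore suffices to pull back a suitable bounded
primitive of a hyperbolic area form. On the hyperbolic plane, bounded primitives are
obtained by applying $d^c$ to
\begin{equation}\label{models}
2\log\cosh\bigl({\textstyle\frac12}\,{\rm dist}(\cdot,\mbox{point})\bigr),\qquad
\log\cosh{\rm dist}(\cdot,\mbox{geodesic}),\qquad-\log{\rm Im}\,z .
\end{equation}

Suppose that $\Phi$ is not discrete. The identity component of its closure preserves
$\hat p_{j_0}$, so it is not transitive and is a one-parameter group. Being its
normalizer's subgroup, $\Phi$ preserves a point, a geodesic or a boundary point. Then
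one of the three primitives is $\Phi$-invariant, and its pullback descends to $Y$.

Suppose that $\Phi$ is discrete. The $\hat p_j$ descend to positive harmonic functions
on the Riemann surface $\Sigma=\Di/\Phi$. So $\Sigma$ is hyperbolic, and it is not a
compact surface with finitely many (or no) punctures. The free group $\pi_1(\Sigma)$ is
a quotient of $\Phi$, hence of $F$. By hypothesis it is finitely generated. Give
$\Sigma$ its complete hyperbolic metric. If $\pi_1(\Sigma)$ is trivial or cyclic,
(\ref{models}) provides a bounded primitive of the area form.

Otherwise $\Sigma$ has finitely many ends, each a cusp or a funnel, and at least one
is a funnel. Use (\ref{models}) on the ends to get a bounded form $\gamma_0$ such that
$d\gamma_0$ equals the area form outside a compact set. The difference of these two
$2$-forms has compact support. It is therefore $d\gamma_1$, where outside a compact
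set $\gamma_1$ is a constant multiple of the angular form on one funnel and is zero on
the other ends. Then $\gamma_0+\gamma_1$ is a bounded primitive, and we pull it back
by the map $Y\to\Sigma$.\eop

We can now prove Theorem \ref{te1}. Replacing $M$ by $M\times\Co{\mathbb P}^1$, we
may assume that $n\geq 2$. Suppose that (a) or (b) fails. Lemma \ref{branch} and
Proposition \ref{pro1} give a random family $(p_h)$ on $Y=\widetilde M/F$. The function
$e=\sup_h|d\log p_h|^2$ is uniformly bounded. Its expectation is $H$-invariant and has
positive integral over $B$.

Let $H_i\subset H$ be finite sets with $|H_ih\triangle H_i|=o(|H_i|)$ for every $h$,
and put $\zeta_i(y)=|H_i|^{-1}\sum_{h\in H_i}\varpi(h^{-1}y)$. Then $\int_Y\zeta_i=1$
and $\int_Y|d\zeta_i|\to 0$. For each realization of the family, Lemma
\ref{primitive} and Stokes' formula give
$$
\int_Y\zeta_i\,e\leq\int_Y\zeta_i\,{\rm tr}\,d\gamma\leq
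C\sup|\gamma|\int_Y|d\zeta_i|\longrightarrow 0 .
$$
By dominated convergence ${\bf E}\int_Y\zeta_ie\to 0$. But
${\bf E}\int_Y\zeta_ie={\bf E}\int_Be>0$ for all $i$. This contradiction proves the
theorem.\eop

\section{Proof of Theorem \ref{te2}.}
Call a finitely generated group {\em tame} if none of its subgroups of finite index
has a branching action. Quotients and finite index subgroups of tame groups are
tame. A subgroup of finite index is quasi-isometric to the whole group. So we have
shown in Section 2 that every group $\Lambda$ as in Theorem \ref{te1} is tame.

For a finitely generated group $\Gamma$ let $\Sigma^1(\Gamma)$ be the set of non-zero
homomorphisms $\chi:\Gamma\to\R$ for which $\{\chi\geq 0\}$ spans a connected subgraph
of the Cayley graph. We need two known facts. In both, $\Gamma_1$ is a subgroup
containing $[\Gamma,\Gamma]$.
\begin{description}
\item[{\rm [BNS]}] The set $\Sigma^1(\Gamma)$ is open and does not depend on the
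generating set. The group $\Gamma_1$ is finitely generated if and only if every
non-zero $\chi$ vanishing on $\Gamma_1$ lies in $\Sigma^1(\Gamma)$.
\item[{\rm [KM]}] Let $\Gamma_1$ be finitely generated and let $\chi:\Gamma_1\to\R$ be
a non-zero homomorphism vanishing on $[\Gamma,\Gamma]$. Then
$\chi\in\Sigma^1(\Gamma_1)$ if and only if all extensions of $\chi$ to $\Gamma$ lie in
$\Sigma^1(\Gamma)$.
\end{description}
\begin{Lm}\label{le3}
Let $\Gamma$ be a tame group.
\begin{description}
\item[{\rm (a)}] If $\Gamma/N$ is virtually nilpotent, then $N$ is finitely generated.
\item[{\rm (b)}] If $\Gamma$ is virtually polycyclic, then it is virtually nilpotent.
\item[{\rm (c)}] If $\Gamma$ is elementary amenable, then it is virtually nilpotent.
\end{description}
\end{Lm}
\pf (a) We may assume that $\Gamma/N$ is torsion-free nilpotent. By Lemma
\ref{branch}, all non-zero homomorphisms $\Gamma/N\to\R$ lie in $\Sigma^1(\Gamma)$. We
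show by induction on the Hirsch length of $\Gamma/N$ that this property alone implies
the assertion.

If $N\neq\Gamma$, choose $\Gamma_1\supset N$ with $\Gamma/\Gamma_1\cong\Z$, and let
$c\in\Gamma$ map to a generator. By [BNS], $\Gamma_1$ is finitely generated. The
elements of ${\rm Hom}(\Gamma_1/N,\R)$ outside $\Sigma^1(\Gamma_1)$ form a closed cone.
It is invariant under $c$, which acts unipotently. If the cone contains a non-zero
vector, then the normalized iterates of this vector under $c$ converge to a non-zero
$c$-invariant $\chi$ in the cone. Such a $\chi$ vanishes on $[\Gamma,\Gamma]$. All its
extensions to $\Gamma$ vanish on $N$ and so lie in $\Sigma^1(\Gamma)$. This contradicts
[KM]. Hence the cone is zero, and the induction hypothesis applies to $\Gamma_1$.

(b) We argue as in [AN] and [Br]. By Mal'cev's theorem we may assume that $\Gamma$ has
a nilpotent normal subgroup $N$ with abelian quotient. Let $a$ be an eigen-character
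of $\Gamma/N$ on $N^{ab}\otimes\Co$. There is a non-zero equivariant homomorphism
$N\to\Co_a$. If $a\neq 1$, then $H^2(\Gamma/N,\Co_a)=0$, so this homomorphism extends
to a cocycle on $\Gamma$. We get an affine action on $\Co$ with linear part $a$ which
contains a non-trivial translation. By Lemma \ref{branch}, $|a|=1$.

Thus all eigenvalues of the action on $N^{ab}$ have modulus $1$. By Kronecker's theorem
they are roots of unity. So $\Gamma'/[N,N]$ is nilpotent for some subgroup
$\Gamma'\supset N$ of finite index. By P.~Hall's criterion $\Gamma'$ is nilpotent.

(c) Let ${\mathcal X}_0$ be the class of trivial groups. Let ${\mathcal X}_{\alpha+1}$
consist of the groups having a normal subgroup which is locally in
${\mathcal X}_\alpha$, with finitely generated virtually abelian quotient. At limit
ordinals take unions. These classes are closed under subgroups, and every elementary
amenable group belongs to one of them [KLM, Section 3]. We prove by induction on
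$\alpha$ that a tame group $\Gamma$ is virtually nilpotent if it has a normal subgroup
$N\in{\mathcal X}_\alpha$ with $\Gamma/N$ virtually nilpotent. The case $N=\Gamma$ is
(c).

Only the step from $\alpha$ to $\alpha+1$ needs an argument. By (a), $N$ is finitely
generated. So it has a characteristic subgroup $N_0$ of finite index such that
$N_1=[N_0,N_0]$ is locally in ${\mathcal X}_\alpha$. The tame group $\Gamma/N_1$ is
virtually polycyclic, hence virtually nilpotent by (b). By (a) again, $N_1$ is finitely
generated. Thus $N_1\in{\mathcal X}_\alpha$, and the induction hypothesis applies.\eop

Now let $H=G/F$ be quasi-isometric to a finitely generated elementary amenable group
$\Lambda$. Amenability is a quasi-isometry invariant, so $H$ is amenable and $\Lambda$
is tame. By Lemma \ref{le3}, $\Lambda$ is virtually nilpotent. Hence $H$ has polynomial
growth, and it is virtually nilpotent by [Gr1].\eop

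\noindent{\bf Proof of Corollary \ref{co1}.} A finitely generated amenable linear group
is virtually solvable [T], so (a) follows from Theorem \ref{te2}. In a properly
ascending HNN extension the kernel of the natural map onto $\Z$ is a strictly
increasing union of subgroups. So neither this kernel nor the commutator subgroup is
finitely generated, and (b) follows from Theorem \ref{te1} with $F=\{1\}$.\eop

\begin{thebibliography}{KLM}
\bibitem[AN]{AN} D.~Arapura and M.~Nori, Solvable fundamental groups of algebraic
varieties and K\"ahler manifolds, Compositio Math. {\bf 116} (1999), 173--188.
\bibitem[BV]{BV} L.~Bartholdi and B.~Vir\'ag, Amenability via random walks, Duke Math.
J. {\bf 130} (2005), 39--56.
\bibitem[BNS]{BNS} R.~Bieri, W.~D.~Neumann and R.~Strebel, A geometric invariant of
discrete groups, Invent. Math. {\bf 90} (1987), 451--477.
\bibitem[Br]{Br} A.~Brudnyi, Solvable quotients of K\"ahler groups, arXiv preprint
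(2002).
\bibitem[Ca]{Ca} F.~Campana, Ensembles de Green--Lazarsfeld et quotients r\'esolubles
des groupes de K\"ahler, J. Algebraic Geom. {\bf 10} (2001), 599--622.
\bibitem[De]{De} T.~Delzant, L'invariant de Bieri--Neumann--Strebel des groupes
fondamentaux des vari\'et\'es k\"ahl\'eriennes, Math. Ann. {\bf 348} (2010), 119--125.
\bibitem[DG]{DG} T.~Delzant and M.~Gromov, Cuts in K\"ahler groups, in: Infinite
Groups: Geometric, Combinatorial and Dynamical Aspects, Progr. Math. {\bf 248},
Birkh\"auser (2005), 31--55.
\bibitem[Dy]{Dy} A.~Dyubina, Instability of the virtual solvability and the property
of being virtually torsion-free for quasi-isometric groups, Internat. Math. Res.
Notices (2000), no.~21, 1097--1101.
\bibitem[Gri]{Gri} R.~I.~Grigorchuk, An example of a finitely presented amenable group
not belonging to the class EG, Sb. Math. {\bf 189} (1998), 75--95.
\bibitem[Gr1]{Gr1} M.~Gromov, Groups of polynomial growth and expanding maps, Publ.
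Math. IH\'ES {\bf 53} (1981), 53--73.
\bibitem[Gr2]{Gr2} M.~Gromov, Sur le groupe fondamental d'une vari\'et\'e
k\"ahl\'erienne, C. R. Acad. Sci. Paris {\bf 308} (1989), 67--70.
\bibitem[KM]{KM} D.~H.~Kochloukova and L.~Mendon\c{c}a, On the
Bieri--Neumann--Strebel--Renz $\Sigma$-invariants of the Bestvina--Brady groups,
arXiv:2010.03689.
\bibitem[KLM]{KLM} P.~H.~Kropholler, P.~A.~Linnell and J.~A.~Moody, Applications of a
new $K$-theoretic theorem to soluble group rings, Proc. Amer. Math. Soc. {\bf 104}
(1988), 675--684.
\bibitem[Le]{Le} G.~Levitt, $\R$-trees and the Bieri--Neumann--Strebel invariant, Publ.
Mat. {\bf 38} (1994), no.~1.
\bibitem[MY]{MY} T.~Meyerovitch and A.~Yadin, Harmonic functions of linear growth on
solvable groups, arXiv:1408.6243.
\bibitem[NR]{NR} T.~Napier and M.~Ramachandran, Filtered ends, proper holomorphic
mappings of K\"ahler manifolds to Riemann surfaces, and K\"ahler groups,
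arXiv:math/0506254.
\bibitem[O1]{O1} OpenAI, Quasi-isometric recognition of virtually polycyclic groups,
preprint (2026), github.com/openai/math.
\bibitem[O2]{O2} OpenAI, An infinite finitely presented simple amenable group, preprint
(2026), github.com/openai/math.
\bibitem[Sh]{Sh} Y.~Shalom, Harmonic analysis, cohomology, and the large-scale geometry
of amenable groups, Acta Math. {\bf 192} (2004), 119--185.
\bibitem[T]{T} J.~Tits, Free subgroups in linear groups, J. Algebra {\bf 20} (1972),
250--270.
\end{thebibliography}
\end{document}
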